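# Long iterations by retractions: covering of the null ideal and the Borel conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present forcing notions as ranges of idempotent Markov operators, and pass limit stages by compactness. Such iterations, of any length, can add dominating reals while prescribed reals stay random over prescribed submodels. We obtain a c.c.c. forcing for $\mathfrak b=\mathfrak d=\theta<\mathrm{cov}(\mathcal N)=\mu$, where $\mu$ may have countable cofinality and $\theta$ may be $\aleph_1$. From an inaccessible cardinal we also obtain the Borel conjecture with $\mathfrak b$ arbitrarily large.

## Annotated content

§0 Introduction

§1 Retractions as forcing notions

[The range of a retraction is the space of names of bounded reals for a complete Boolean algebra (1.4).]

§2 Randomness is preserved in limits

[We define when an operator respects a pair (2.1), show that this yields random reals (2.3), and prove the iteration lemma (2.4).]

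§3 On adding a dominating real with predictors

[The successor step. The main point is Lemma 3.4.]

§4 Continuing [Sh:707, §7]

[The main theorem, 4.1.]

§5 On the Borel conjecture with large $\mathfrak b$

[Theorem 5.1.]

## §0 Introduction

In [Sh:707] Shelah looked for long iterations which add dominating reals and keep given random reals random. He obtained preservation of a weaker property, which corresponds to a subideal $\mathrm{Null}_{\mathcal G}$ of the null ideal $\mathcal N$. His Theorem 7.2 gives a proper $\aleph_2$-c.c. forcing for $\mathfrak b=\mathfrak d=\theta<\mathrm{cov}(\mathrm{Null}_{\mathcal G})=\mu$. There $\mu$ may have countable cofinality, and $\theta$ must exceed the continuum of the ground model. The case of $\mathcal N$ itself is left open. So is the Borel conjecture with large $\mathfrak b$, of which §6 there treats a weak relative.

Theorem 4.1 gives the result for $\mathcal N$, by a c.c.c. forcing and for any regular uncountable $\theta<\mu$. Unlike [Sh:707], we take the size of the forcing to be regular. Let $\mathcal E$ be the $\sigma$-ideal generated by the closed null sets. A special case is the consistency, relative to ZFC, of
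$$\mathfrak d=\mathrm{non}(\mathcal N)=\aleph_1<\mathrm{cov}(\mathcal N)=\mathrm{cov}(\mathcal E)=\aleph_\omega .$$
Theorem 5.1 gives, from an inaccessible, the Borel conjecture with $\mathfrak b=\mathfrak d$ any prescribed regular cardinal above $\aleph_1$.

The consistency of $\mathrm{cov}(\mathcal N)=\aleph_\omega$ is due to Shelah [Sh:592]. That proof uses a finite support iteration, and there $\mathfrak d>\aleph_\omega$. Bartoszyński showed that $\mathrm{cov}(\mathcal N)\le\mathfrak b$ implies that $\mathrm{cov}(\mathcal N)$ has uncountable cofinality ([Ba], [BJ, Ch. 5]). Miller showed the same for $\mathrm{cov}(\mathcal E)$ when $\mathrm{cov}(\mathcal E)\le\mathfrak d$ (see [BSh:439, §4]). By 4.1, Miller's hypothesis cannot be dropped. Remark 7.3(2) of [Sh:707] asserts, without proof, that $\mathrm{cov}(\mathcal E)=\mu$ in the model built there. We use nothing from that construction.

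The Borel conjecture holds in Laver's model [La], and Judah, Shelah and Woodin [JShW] obtained it with large continuum. In these models $\mathfrak b=\aleph_2$, and we know of no earlier model of it with $\mathfrak b>\aleph_2$.

Several ingredients are borrowed.

- Ranges of positive idempotents, and the use of the Ellis lemma to find them, come from the theory of injective operator systems ([CE], [Ha], [Pa]).
- Definition 2.1 is modelled on Solovay's extension of a finitely additive measure to a random extension. Such measures are central in [Sh:592].
- The dominating real is a relative of Laver forcing with ultrafilters, as used in [Sh:707]. Predictors are due to Blass [Bl].
- Brendle [Br] also proves the c.c.c. of a nonstandard iteration by means of strictly positive finitely additive measures. His limit construction is different.

A real is a member of $2^\omega$. Standard facts on random forcing and strong measure zero are in [BJ].

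## §1 Retractions as forcing notions

**1.1 Notation.** 1) A *coordinate* $j$ comes with a copy $X_j$ of the Cantor space and a Borel probability measure on it which is positive on nonempty open sets. For a set $J$ of coordinates, $X_J$ is the product, with the product measure $m$.

2) For a nonempty set $S$ let $M(S,J)=\ell^\infty(S,L^\infty(X_J))$, with real scalars. This is a dual Banach space, and limits in it are weak\* limits. If $J\subseteq J'$, we regard $M(S,J)$ as a subspace of $M(S,J')$.

3) A *part* $D$ consists of an equivalence relation on $S$ and a set of coordinates. The space $M_D$ consists of the $f\in M(S,J)$ which are constant on the classes and depend only on those coordinates. Such $f$ are *supported by* $D$. The space $M_D$ is weak\* closed and closed under bounded suprema. The expressions $j\in D$, $D\cup t$ and $D\cap J'$ refer to the set of coordinates, with the equivalence relation unchanged.

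4) Each member of $L^\infty(X_J)$ has a countable support, and the intersection of two of its supports is a support.

In §4 the set $S$ is a singleton, so a part is just a set of coordinates.

**1.2 Definition.** A *Markov operator* on $M=M(S,J)$ is a positive linear map $T:M\to M$ with $T1=1$. It need not be weak\* continuous. A *retraction* is an idempotent Markov operator.

**1.3 Fact.** The Markov operators form a compact space under pointwise weak\* convergence, and $T\mapsto TT'$ is continuous for each $T'$. Hence every nonempty closed subsemigroup contains a retraction.

The last sentence is the Ellis–Numakura lemma [El]: a nonempty compact Hausdorff semigroup with continuous right translations has an idempotent.

**1.4 Claim.** Let $\rho$ be a retraction on $M$, with range $H$. Here $\sup$ is computed in $M$.

1) Each nonempty bounded $F\subseteq H$ has a least upper bound in $H$, namely $\rho(\sup F)$.

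2) There is a complete Boolean algebra $\mathbb B\subseteq H$ such that $H$, as an ordered vector space with unit, is the space of bounded $\mathbb B$-names of real numbers modulo forced equality. Each $b\in\mathbb B$ names its own truth value. Every $\{0,1\}$-valued member of $H$ lies in $\mathbb B$.

3) If $\rho M_D\subseteq M_D$, then $\mathbb B_D=\mathbb B\cap M_D$ is a complete subalgebra, and $H_D=H\cap M_D$ is the space of bounded $\mathbb B_D$-names.

4) Nonzero members of $\mathbb B$ have norm $1$, and disjoint $b,b'$ satisfy $b+b'\le1$. If $S$ is a singleton, the integral is a strictly positive finitely additive probability on $\mathbb B$.

*Proof.* 1) If $f\in F$, then $\rho(\sup F)\ge\rho f=f$. If $h\in H$ bounds $F$, then $h=\rho h\ge\rho(\sup F)$.

2) By (1), $H$ is a Dedekind complete vector lattice with a strong unit. Such a lattice is isomorphic to $C(K)$, where $K$ is the Stone space of the complete Boolean algebra $\mathbb B=\{b:b\wedge(1-b)=0\}$; see [Fr, §363]. The space $C(K)$ is the space of bounded $\mathbb B$-names of real numbers; see [Je].

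3) By (1), $H_D$ is closed under the suprema of $H$. So $\mathbb B_D$ is a complete subalgebra, and $[\![f>q]\!]=\bigvee_n(1\wedge n(f-q)^+)\in\mathbb B_D$ for $f\in H_D$. Conversely, a bounded $\mathbb B_D$-name is a norm limit of linear combinations of members of $\mathbb B_D$.

4) The order, the addition and the norm of $H$ are those of $M$. $\square_{1.4}$

For a generic $G\subseteq\mathbb B$ we write $W=V[G]$ and $W_D=V[G\cap\mathbb B_D]$. A name for a real is identified with a member of $\mathbb B^\omega$. Products and absolute values of members of $H$ are always taken as names. By 1.4(3), if a retraction on $M(S,J')$ extends $\rho$, then $\mathbb B$ is a complete subalgebra of its algebra.

**1.5 Claim.** Fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. For a bounded sequence $\langle v_n\rangle$ in $H$ let
$$\mathrm{Lim}_n v_n=\rho\big(\lim\nolimits_{n\to\mathcal U}v_n\big).$$
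Then $\mathrm{Lim}$ is linear, and $\liminf v_n\le\mathrm{Lim}_n v_n\le\limsup v_n$ is forced. If $\rho M_D\subseteq M_D$ and all $v_n\in H_D$, then $\mathrm{Lim}_n v_n\in H_D$.

*Proof.* Let $w_k\in H$ name the supremum of $\{v_n:n\ge k\}$. Then $\lim_{\mathcal U}v_n\le w_k$, so $\mathrm{Lim}_n v_n\le w_k$ for all $k$. The lower bound is symmetric, and the rest is immediate. $\square_{1.5}$

**1.6 Claim.** Let $Y=X_I$, where $I\cap J=\emptyset$, and let $M^+=M(S,J\cup I)$. For $f\in M^+$ and clopen $U\subseteq Y$, let $\int_Uf\in M$ be the integral over $U$ in the variable from $Y$. Put
$$H[Y]=\{f\in M^+:\textstyle\int_Uf\in H\text{ for all clopen }U\}.$$

1) For $f\in M^+$ there is a unique $\mathbb B$-name $\hat f$ for a member of $L^\infty(Y)$ such that $\int_U\hat f=\rho(\int_Uf)$ for all clopen $U$. The map $f\mapsto\hat f$ is positive, linear and unital.

2) This map is an order isomorphism from $H[Y]$ onto the space of bounded names for members of $L^\infty(Y)$.

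*Proof.* 1) Suppose $0\le f\le1$. In $W$ the function $U\mapsto\rho(\int_Uf)$ is additive and lies between $0$ and $m$. So it has a unique density, with values in $[0,1]$. Extend by linearity.

2) We have $f\ge0$ iff all $\int_Uf\ge0$, so the map is an order embedding on $H[Y]$. Given a name $u$ with $0\le u\le1$, let $h_U\in H$ name $\int_Uu$. Consider the functions $\sum_{U\in\mathcal Q}h_U1_U/m(U)$, where $\mathcal Q$ runs over the finite clopen partitions of $Y$, directed by refinement. Any cluster point $f$ satisfies $\int_Uf=h_U$ for all $U$. $\square_{1.6}$

## §2 Randomness is preserved in limits

**2.1 Definition.** 1) A *pair* $(D,t)$ consists of a part $D$ and a finite nonempty set $t$ of coordinates outside $D$, each carrying the Lebesgue measure on $2^\omega$.

2) A Markov operator $T$ *respects* $(D,t)$ if:

- (a) $TM_D\subseteq M_D$ and $TM_{D\cup t}\subseteq M_{D\cup t}$;
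- (b) $T(\int_Uf)=\int_UTf$ for all $f\in M_{D\cup t}$ and clopen $U\subseteq X_t$.

When $T$ acts on $M(S,J)$, coordinates of $D$ outside $J$ are ignored.

**2.2 Observation.** 1) The operators which respect a given family of pairs form a closed semigroup.

2) Suppose $t\subseteq J'\subseteq J$, and let $E:M(S,J)\to M(S,J')$ integrate out the other coordinates. If $T$ acts on $M(S,J')$ and respects $(D,t)$, then $TE$ respects $(D,t)$.

**2.3 Claim.** Assume that the retraction $\rho$ respects $(D,t)$. *Then*:

- (α) $[\![r_t\in U]\!]=1_U$, for clopen $U\subseteq X_t$, defines a name $r_t=\langle r_j:j\in t\rangle$;
- (β) $r_t$ is forced to be random over $W_D$, and $W_{D\cup t}=W_D[r_t]$;
- (γ) on $H_{D\cup t}$, each $\int_U$ commutes with multiplication by members of $H_D$.

*Proof.* Apply 1.6 to $\rho\restriction M_D$ and $Y=X_t$. By 2.1(2), a member $f$ of $M_{D\cup t}$ is fixed by $\rho$ iff all $\int_Uf$ are. Thus $H_{D\cup t}=H_D[X_t]$.

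So $H_{D\cup t}$ is isomorphic to the space of bounded $\mathbb B_D$-names for members of $L^\infty(X_t)$. This is the space of bounded names of real numbers for $\mathbb B_D*\mathrm{Random}$. A unital order isomorphism between spaces $C(K)$ is multiplicative, which gives (γ). It also restricts to an isomorphism of $\mathbb B_{D\cup t}$ with $\mathbb B_D*\mathrm{Random}$. This isomorphism fixes $\mathbb B_D$ and sends $1_U$ to the event that the random point is in $U$. $\square_{2.3}$

**2.4 Lemma.** Assume:

- (a) $\delta$ is a limit ordinal and $\langle J_\xi:\xi<\delta\rangle$ is increasing with union $J$;
- (b) $\rho_\xi$ is a retraction on $M(S,J_\xi)$ which extends $\rho_\zeta$ for $\zeta<\xi$;
- (c) $\mathcal P$ is a family of pairs $(D,t)$ with $t\subseteq J_0$, respected by every $\rho_\xi$.

*Then* some retraction on $M(S,J)$ extends every $\rho_\xi$ and respects $\mathcal P$.

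*Proof.* Let $\Sigma_\xi$ be the set of Markov operators on $M(S,J)$ which extend $\rho_\xi$ and respect $\mathcal P$. It is closed. It is a semigroup since $\rho_\xi$ is idempotent, and it is nonempty by 2.2(2). The $\Sigma_\xi$ decrease, so their intersection is a nonempty closed semigroup. Apply 1.3. $\square_{2.4}$

## §3 On adding a dominating real with predictors

**3.1 Context.** Let $\rho$ be a retraction on $M=M(S,J)$, with $H,\mathbb B,W$ as above. We add a coordinate $e$ and a set $\Lambda$ of coordinates, called *labels*.

- $X_e=\mathcal P(\omega)$. Its measure is concentrated on the finite sets and is positive on each of them.
- For $a\in\Lambda$, $X_a$ is the set of functions $2^{<\omega}\to2$, with the coin tossing measure.

Let $Y$ be the product of the new coordinates, and let $M^+$ be as in 1.6. Points of $Y$ are written $(\eta,c)$, with $\eta\subseteq\omega$ and $c:\Lambda\times2^{<\omega}\to2$. We call $(a,s)\in\Lambda\times2^n$ a *place of level $n$*. Let $N_k$ be the indicator of $\{(\eta,c):\eta\not\subseteq k\}$. Throughout this section $H_D,\mathbb B_D,W_D$ refer to $\rho$.

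**3.2 Definition.** 1) A *task* is a family $\langle(a_i,b_i,x_i,y_i):i\in I\rangle$, where $a_i\in\Lambda$, $b_i\in\mathbb B$, and $x_i,y_i$ are $\mathbb B$-names of reals. We demand that if $a_i=a_j$, then $b_i\wedge b_j$ forces $x_i=x_j\Rightarrow y_i=y_j$.

2) Its *tests* are the following $\mathbb B$-names of closed subsets of $Y$:

- (a) the clopen sets from $V$;
- (b) for $k<\omega$ and a name $\varphi$ for a member of $\omega^\omega$, the set
$$K_{\varphi,k}=\{(\eta,c):n'>\varphi(n)\text{ whenever }n<n'\text{ are in }\eta\text{ and }n'\ge k\};$$
- (c) for $k<\omega$ and $i\in I$, the set $K_{i,k}$, which is $Y$ if $b_i\notin G$ and otherwise is
$$\{(\eta,c):c(a_i,x_i\restriction n)=y_i(n)\text{ for all }n\in\eta\setminus k\}.$$

For a test $K$, let $1_K\in H[Y]$ correspond under 1.6(2) to the indicator of $K$.

3) A *solution* is a Markov operator $T$ on $M^+$ which extends $\rho$, fixes $1_K$ for every test $K$, and satisfies $TN_k=1$ for all $k$.

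The solutions form a closed semigroup.

**3.3 Claim.** Let $\rho^+$ be a retraction which is a solution, and let $\mathbb B^+$ be its algebra. Define a name $(l,\mathbf c)$ by $[\![(l,\mathbf c)\in U]\!]=1_U$ for clopen $U\subseteq Y$. *Then* $\mathbb B^+$ forces:

- (α) $l$ is infinite, and some function dominates $W\cap\omega^\omega$;
- (β) if $b_i\in G$, then $\mathbf c(a_i,x_i\restriction n)=y_i(n)$ for all but finitely many $n\in l$.

*Proof.* By 1.4(1), $[\![l\not\subseteq k]\!]=\rho^+N_k=1$. So $l$ is infinite.

Let $K$ be a test. For clopen $U$ put $d_U=[\![K\cap U=\emptyset]\!]\in\mathbb B$. By 1.6(2), $\min(d_U,1_U)\le1-1_K$ in $M^+$. Applying $\rho^+$ gives $d_U\wedge1_U\le1-1_K$, with the meet taken in $\mathbb B^+$. The join of these meets over all $U$ is $[\![(l,\mathbf c)\notin K]\!]$. Hence
$$[\![(l,\mathbf c)\in K]\!]\ge1_K .$$

For $K=K_{\varphi,k}$ or $K=K_{i,k}$ we have $1_K\ge1-N_k$. Also $\sup_k(1-N_k)=1$, since $\eta$ is almost surely finite. So for each $\varphi$ and $i$, the point $(l,\mathbf c)$ is forced to lie in some $K_{\varphi,k}$ and in some $K_{i,k}$. This gives (β). It also shows that the function sending $n$ to the second member of $l$ above $n$ dominates every increasing function in $W$. $\square_{3.3}$

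**3.4 Lemma.** Assume that a task and a family $\mathcal P$ of pairs are given, and that for each $(D,t)\in\mathcal P$:

- (a) $t\subseteq J$ and $\rho$ respects $(D,t)$;
- (b) if $D$ contains a label, then $e\in D$;
- (c) for each $i$ with $a_i\in D$, *either* $b_i,x_i,y_i$ are supported by $D$ *or* $b_i\Vdash x_i\notin W_{D\cup t}$.

*Then* some retraction on $M^+$ is a solution and respects $\mathcal P$.

*Proof.* For each finite $F\subseteq I$ we construct a Markov operator $\Pi_F$ which respects $\mathcal P$ and meets every demand on a solution, except possibly those for $K_{i,k}$ with $i\notin F$. A cluster point of the $\Pi_F$ is then a solution which respects $\mathcal P$, and 1.3 finishes the proof.

**Stage A: the operator.** For finite $\eta\subseteq\omega$ and a finite set $\sigma$ of places, let
$$u[\eta,\sigma]=\int u(\eta,c)\prod_{p\in\sigma}(-1)^{c(p)}\,dc .$$
This makes sense for $u\in L^\infty(Y)$ in $W$, and also for $u\in M^+$, when the value is in $M$. These coefficients determine $u$. By norm approximation in 1.6(1), $\hat f[\eta,\sigma]=\rho(f[\eta,\sigma])$.

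Fix a linear order of $I$ and work in $W$. Let $F(G)$ be the set of $i\in F$ such that $b_i\in G$ and no earlier $j\in F$ has $b_j\in G$ and $(a_j,x_j)=(a_i,x_i)$. Put $p_i(n)=(a_i,x_i\restriction n)$. For all large $n$, the places $p_i(n)$ with $i\in F(G)$ are distinct.

If they are distinct, let $(P_{F,n}u)(\eta,c)$ be the average of $u(\eta\cup\{n\},c')$ over those $c'$ which agree with $c$ off level $n$ and satisfy $c'(p_i(n))=y_i(n)$ for $i\in F(G)$. Otherwise let $P_{F,n}$ be the identity.

In the first case we are integrating level $n$ against the density $\prod_{i\in F(G)}(1+(-1)^{y_i(n)+c'(p_i(n))})$. So if $n$ also exceeds the levels in $\sigma$, then
$$(P_{F,n}u)[\eta,\sigma]=\sum_{E\subseteq F(G)}(-1)^{\sum_{i\in E}y_i(n)}\;u\big[\eta\cup\{n\},\ \sigma\cup\{p_i(n):i\in E\}\big].\tag{1}$$

Return to $V$. For $f\in M^+$ let $f_n\in H[Y]$ correspond to $P_{F,n}\hat f$, and let $f'=\lim_{\mathcal U}f_n$. Let $\Pi_Ff\in H[Y]$ correspond to $\widehat{f'}$. Then $\Pi_F$ is a Markov operator, and
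$$(\Pi_Ff)[\eta,\sigma]=\mathrm{Lim}_n\,(P_{F,n}\hat f)[\eta,\sigma].\tag{2}$$

**Stage B: the tests.** If $f\in M$, then $\hat f$ is the constant $\rho f$, so $\Pi_Ff=\rho f$.

Let $K$ be a test, with $i\in F$ if $K=K_{i,k}$. Fix a finite $\eta$. In $W$, for all large $n$, the operator $P_{F,n}$ leaves the indicator of $K$ unchanged on the fibre over $\eta$:

- for a clopen set, because it depends on finitely many bits;
- for $K_{\varphi,k}$, once $n$ exceeds all members of $\eta\cup\varphi[\eta]$;
- for $K_{i,k}$, because $c'(p_i(n))=y_i(n)$ is imposed when $b_i\in G$. If $i\notin F(G)$, this uses the demand in 3.2(1).

Similarly, $P_{F,n}N_k=1$ for large $n$. By (2) and 1.5, $\Pi_F1_K=1_K$ and $\Pi_FN_k=1$.

**Stage C: reals outside $W_{D\cup t}$ have no effect.** Let $(D,t)\in\mathcal P$. If $e\notin D$, then $M^+_{D\cup t}\subseteq M$ by (b), and $\Pi_F$ respects $(D,t)$ because it extends $\rho$. So assume $e\in D$. Let $F_0$ be the set of $i\in F$ such that $a_i\in D$ and $b_i,x_i,y_i$ are supported by $D$. We prove
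$$\Pi_Ff=\Pi_{F_0}f\qquad\text{for }f\in M^+_{D\cup t}.\tag{3}$$

Suppose that $i\in F_0$, $j\in F\setminus F_0$, $a_i=a_j$ and $b_i,b_j\in G$. Then $x_i\in W_D$, and $x_j\notin W_{D\cup t}$ by (c), so $x_i\ne x_j$. Hence $F_0(G)=F(G)\cap F_0$.

Fix $f,\eta,\sigma$ and a set $E\subseteq F$ with $E\not\subseteq F_0$. Let $v_n$ name the term of (1) for $E$ and $u=\hat f$, provided that $E\subseteq F(G)$ and (1) applies to $n$. Otherwise let $v_n$ be $0$. By (1), (2) and 1.5 it suffices to show that $\mathrm{Lim}_n v_n=0$.

All coefficients of $\hat f$ lie in $H_{D\cup t}$, and those which mention a label outside $D$ vanish. Pick $i\in E\setminus F_0$. If $a_i\notin D$, then all $v_n=0$. So assume $a_i\in D$. Then $b_i\Vdash x_i\notin W_{D\cup t}$.

For $s\in2^{<\omega}$ and $n$ above the levels in $\sigma$, put
$$q_n(s)=\sum_\tau\big|\{(a,s')\in\tau:s\subseteq s'\}\big|\cdot\hat f[\eta\cup\{n\},\sigma\cup\tau]^2 .$$
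Here $\tau$ ranges over the sets of at most $|F|$ places of level $n$ with labels in $\{a_j:j\in F\}$. For the remaining $n$ put $q_n(s)=0$. Then $q_n(s)\in H_{D\cup t}$, and Bessel's inequality in $W$ gives $0\le q_n(s)\le|F|\,\|f\|^2$. For $n>|s|$ we have $q_n(s)=q_n(s^\frown0)+q_n(s^\frown1)$.

Therefore $q(s)=\mathrm{Lim}_n q_n(s)$ defines a finite Borel measure on $2^\omega$ which belongs to $W_{D\cup t}$. Its atoms belong to $W_{D\cup t}$ too, since for $\varepsilon>0$ the tree $\{s:q(s)>\varepsilon\}$ has levels of bounded size.

Work in $W$. If $E\not\subseteq F(G)$, then all $v_n=0$, and we are done by 1.5. Otherwise $b_i\in G$, so $x_i$ is not an atom, and $q(x_i\restriction k)\to0$. For $\varepsilon>0$ and $s=x_i\restriction k$ we have, for all large $n$,
$$\pm v_n\le\varepsilon+v_n^2/\varepsilon\le\varepsilon+q_n(s)/\varepsilon .$$
Claim 1.5 applies to the sequences $\langle\varepsilon+q_n(s)/\varepsilon\mp v_n\rangle$ for every $s$ and every rational $\varepsilon>0$. Hence
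$$|\mathrm{Lim}_n v_n|\le\varepsilon+q(x_i\restriction k)/\varepsilon .$$
Let $k\to\infty$ and then $\varepsilon\to0$. This proves (3).

**Stage D: $\Pi_{F_0}$ respects $(D,t)$.** Let $D'$ be $D$ or $D\cup t$, and let $f\in M^+_{D'}$. The data of $F_0$ are $\mathbb B_D$-names. So for $n$ above the levels in $\sigma$, the coefficient $(P_{F_0,n}\hat f)[\eta,\sigma]$ is a finite sum of terms
$$d\cdot\rho(f[\eta',\sigma']),$$
where $d\in H_D$, $\sigma'\supseteq\sigma$, and $d,\eta',\sigma'$ do not depend on $f$.

By (2), the coefficients of $\Pi_{F_0}f$ lie in $H_{D'}$, and they vanish if $\sigma$ mentions a label outside $D$. Thus $\Pi_{F_0}f\in M^+_{D'}$.

For clopen $U\subseteq X_t$, the map $\int_U$ commutes with taking coefficients and with weak\* limits. It commutes with $\rho$ on $M_{D\cup t}$ by (a), and with multiplication by $d$ by 2.3(γ). So it commutes with $\Pi_{F_0}$ on $M^+_{D\cup t}$. By (3), $\Pi_F$ respects $(D,t)$. $\square_{3.4}$

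## §4 Continuing [Sh:707, §7]

**4.1 Theorem.** Assume:

- (a) $\aleph_0<\theta<\mu<\lambda$ are cardinals, with $\theta$ and $\lambda$ regular;
- (b) $\lambda^{\aleph_0}=\lambda$, and $\nu^{\aleph_0}<\mu$ for all $\nu<\mu$.

*Then* there is a complete Boolean algebra $\mathbb B$ such that:

- (α) $|\mathbb B|=\lambda$, and $\mathbb B$ has a strictly positive finitely additive probability, so it is c.c.c.;
- (β) $\mathbb B$ forces $\mathrm{cov}(\mathcal N)=\mathrm{cov}(\mathcal E)=\mu$;
- (γ) $\mathbb B$ forces $\mathfrak b=\mathfrak d=\theta$;
- (δ) $\mathbb B$ forces $\mathrm{non}(\mathcal N)=\aleph_1$ and $2^{\aleph_0}=\lambda$.

*Proof.* **Stage A: the setting.** Let $S$ be a singleton. Let $J_0$ consist of the ordinals $\beta<\lambda$ and of further coordinates $\alpha'$ for $0<\alpha<\omega_1$, all with Lebesgue measure. At step $\xi<\theta$ we add, as in 3.1, a coordinate $e_\xi$ and the labels $\Lambda_\xi=\{\xi\}\times\mu\times\omega_1$. Let $J_\xi$ be the set of coordinates present before step $\xi$, and let $J=J_\theta$.

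The label $(\xi,\nu,\alpha)$ has *colour* $\nu$ and *depth* $\alpha$. The coordinate $\alpha'$ has depth $\alpha$, and all remaining coordinates have depth $0$. Let $D^\alpha$ be the set of coordinates of depth $<\alpha$. Fix $\mathrm{col}:\lambda\to\mu$ with every fibre stationary.

By induction we choose retractions $\rho_\xi$ on $M(S,J_\xi)$, each extending the earlier ones, and decreasing clubs $C_\xi\subseteq\lambda$. At step $\xi$ we also choose a function $h_\xi:[J]^{\le\aleph_0}\to[J]^{\le2^{\aleph_0}}$.

Call $D\subseteq J$ *$\xi$-closed* if $|D|<\mu$, all $e_\zeta$ ($\zeta<\theta$) are in $D$, and $h_\zeta(u)\subseteq D$ for $\zeta<\xi$ and countable $u\subseteq D$. By (b), each subset of $J$ of size $<\mu$ lies in a $\xi$-closed set. The intersection of two $\xi$-closed sets is $\xi$-closed.

Call $(D,t)$ a *$\xi$-pair* if:

- $D$ is $\xi$-closed, and $t\subseteq C_\xi$ is finite and nonempty;
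- $D\cap\lambda\subseteq\min t$;
- no label in $D$ has colour $\mathrm{col}(\beta)$ with $\beta\in t$.

The inductive demand is that $\rho_\xi$ respects all $\xi$-pairs and all pairs $(D^\alpha,\{\alpha'\})$.

Let $\rho_0$ be the identity and $C_0=\lambda$. At a limit, intersect the clubs and use 2.4. Stages B–D carry out step $\xi$. In them, names and models refer to the algebra $\mathbb B_\xi$ of $\rho_\xi$.

**Stage B: ranks.** List the names of reals without repetition as $\langle x_i:i<\lambda\rangle$. The *rank* of a real of $W$ is the least $i$ such that $x_i$ evaluates to it. Let $b_j=[\![x_j\text{ has rank }j]\!]$. By the c.c.c., each name has countably many possible ranks.

For countable $u$, at most $2^{\aleph_0}$ names $x_i$ are supported by $u$. For each of them put into $h_\xi(u)$ the coordinate $i$, together with countable supports of $x_j$ and $b_j$ for every possible rank $j$ of $x_i$. Then:

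$(*)_1$ If $(D,t)$ is a $(\xi+1)$-pair and $j<\lambda$, then either $x_j,b_j$ are supported by $D$, or $b_j\Vdash x_j\notin W_D$.

**Stage C: the club.** Fix a standard coding in which each real $x$ codes, for each finite arity, a Borel function $\psi_x$ with values in $2^\omega$.

Let $Z$ be the set of $\beta<\lambda$ for which there are a $\xi$-pair $(D_\beta,s\cup\{\beta\})$ with $s\subseteq\beta$, ordinals $i,j<\beta$ with $x_i$ supported by $D_\beta$, and a nonzero condition $p_\beta$ which forces
$$\psi_{x_i}(r_s,r_\beta)=x_j\quad\text{and}\quad\{y:\psi_{x_i}(r_s,y)=x_j\}\text{ is null}.$$

$(*)_2$ $Z$ is not stationary.

[Why? Otherwise Fodor's lemma makes $s,i,j$ constant on a stationary set. By the c.c.c. there are $\beta<\beta'$ in this set with $p_\beta\wedge p_{\beta'}\neq0$. Let $D=D_\beta\cap D_{\beta'}$. Then $D$ supports $x_i$, and $(D,s\cup\{\beta,\beta'\})$ is a $\xi$-pair. By 2.3, $(r_\beta,r_{\beta'})$ is random over $W_D[r_s]$. Put $\varphi=\psi_{x_i}(r_s,\cdot)$. The Borel set
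$$\{(y,y'):\varphi(y)=\varphi(y')\text{ and }\varphi^{-1}\{\varphi(y)\}\text{ is null}\}$$
is coded in $W_D[r_s]$, and it is null by Fubini's theorem. But $p_\beta\wedge p_{\beta'}$ forces $(r_\beta,r_{\beta'})$ into it.]

Choose a club $C_{\xi+1}\subseteq C_\xi\setminus Z$ such that for $\gamma\in C_{\xi+1}$, $i<\gamma$ and finite $s\subseteq\gamma$, all possible ranks of $\psi_{x_i}(r_s)$ are below $\gamma$. For $j<\lambda$ let $\beta(j)=\sup(C_{\xi+1}\cap(j+1))$.

$(*)_3$ If $(D,t)$ is a $(\xi+1)$-pair and $x\in W_{D\cup t}\setminus W_D$ is a real of rank $j$, then $\beta(j)\in t$.

[Why? Let $s\cup\{\beta\}$, with $s\subseteq\beta$, be the shortest initial segment of $t$ such that $x\in W_D[r_s,r_\beta]$. Then $x=\psi_{x_i}(r_s,r_\beta)$ for some $x_i$ supported by $D$. By the choice of $h_\xi$ we have $i\in D$, so $i<\beta$. Thus $j$ is below the next member of $C_{\xi+1}$ after $\beta$.

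The values which $\psi_{x_i}(r_s,\cdot)$ takes on sets of positive measure lie in $W_D[r_s]$, and $x$ does not. So the fibre of $x$ is null. Since $\beta\notin Z$, we get $j\ge\beta$. Hence $\beta(j)=\beta$.]

**Stage D: the task.** For $j<\lambda$ choose $\alpha_j<\omega_1$ above the depths of all coordinates in countable supports of $x_j$ and $b_j$. Put $a_j=(\xi,\mathrm{col}(\beta(j)),\alpha_j)$, and take the task $\langle(a_j,b_j,x_j,x_j):j<\lambda\rangle$.

We check 3.4(c). If $a_j\in D^\alpha$, then $D^\alpha$ supports $x_j$ and $b_j$. If $(D,t)$ is a $(\xi+1)$-pair and $a_j\in D$, then $\beta(j)\notin t$ by the demand on colours. So $b_j\Vdash x_j\notin W_{D\cup t}\setminus W_D$ by $(*)_3$, and $(*)_1$ gives the required alternative.

Let $\rho_{\xi+1}$ be given by 3.4, and let $(l_\xi,\mathbf c_\xi)$ be as in 3.3.

**Stage E: the final model.** Let $\mathbb B=\bigcup_{\xi<\theta}\mathbb B_\xi$. By 1.4(4) the integral is a strictly positive finitely additive probability on $\mathbb B$, so $\mathbb B$ is c.c.c. Every countable subset of $\mathbb B$ lies in some $\mathbb B_\xi$. Hence $\mathbb B$ is complete, each $\mathbb B_\xi$ is a complete subalgebra, and every real lies in some $W_\xi=V[G\cap\mathbb B_\xi]$.

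We have $|\mathbb B|=\lambda=\lambda^{\aleph_0}$, and the $r_\beta$ are distinct, so $2^{\aleph_0}=\lambda$. By 3.3(α) there is a scale of length $\theta$. This gives (γ).

For $\xi<\theta$ and $a\in\Lambda_\xi$, the set
$$\{x:x(n)=\mathbf c_\xi(a,x\restriction n)\text{ for all but finitely many }n\in l_\xi\}$$
is a countable union of closed null sets. There are at most $\mu$ such sets. By 3.3(β), those of step $\xi$ cover the reals of $W_\xi$. Hence $\mathrm{cov}(\mathcal N)\le\mathrm{cov}(\mathcal E)\le\mu$.

Now take fewer than $\mu$ Borel null sets in $V[G]$. By the c.c.c., one $\theta$-closed $D\in V$ supports names for all their codes. Choose a colour $\nu$ which no label in $D$ has. Choose $\beta\in\bigcap_{\xi<\theta}C_\xi$ above $D\cap\lambda$ with $\mathrm{col}(\beta)=\nu$. Then $(D,\{\beta\})$ is a $\xi$-pair for every $\xi<\theta$. By 2.3, $r_\beta$ avoids all the given sets. This proves (β).

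Finally, each name for a real is supported by $D^\alpha$ for all large $\alpha<\omega_1$. By 2.3, each null set contains only countably many of the reals $r_{\alpha'}$. So $\mathrm{non}(\mathcal N)=\aleph_1$. $\square_{4.1}$

**4.2 Conclusion.** Under GCH, for each $0<n<\omega$ some c.c.c. forcing gives
$$\mathfrak b=\mathfrak d=\aleph_n,\qquad \mathrm{cov}(\mathcal N)=\mathrm{cov}(\mathcal E)=\aleph_\omega,\qquad 2^{\aleph_0}=\aleph_{\omega+1}.$$

**4.3 Remark.** In the model of 4.1, $\mathrm{cov}(\mathrm{Null}_{\mathcal G})=\mu$ for every dominating family $\mathcal G$, in the notation of [Sh:707, §4]. An example is the family of increasing functions of the inner model $V[\langle l_\xi:\xi<\theta\rangle]$. For $\mathcal G$ taken from $V$ we claim only the inequality $\ge\mu$.

Indeed, $\mathrm{Null}_{\mathcal G}\subseteq\mathcal N$, so it suffices to see that $\mathcal E\subseteq\mathrm{Null}_{\mathcal G}$. Given a closed null set $K$, choose clopen $U_n\supseteq K$ of relative measure at most $1/(n+2)$ in each cylinder of length $n$. Let $T_n$ be the tree of the complement of $U_n$. Choose $g\in\mathcal G$ such that, for large $n$, $U_n$ depends only on the first $g(n)$ bits. Then $T_n\in\mathbf T_g$ for large $n$, the $T_n$ converge to $2^{<\omega}$, and no member of $K$ is a branch of any $T_n$.

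## §5 On the Borel conjecture with large $\mathfrak b$

The plan is to preserve a Sierpiński set $R$ and to tie every uncountable set of reals to $R$. The inaccessible ensures that each model $W_D$ we use has only countably many reals. A group action ensures that the relevant Boolean values are supported by $D$.

**5.1 Theorem.** Assume that $\kappa$ is strongly inaccessible and $\kappa<\theta=\mathrm{cf}(\theta)\le\lambda=\lambda^\kappa$. *Then* in some forcing extension which preserves all cardinals and cofinalities $\ge\kappa$:

- (α) $\kappa=\aleph_1$, $\mathfrak b=\mathfrak d=\theta$ and $2^{\aleph_0}=\lambda$;
- (β) there is a Sierpiński set of size $\lambda$;
- (γ) every strong measure zero set is countable.

*Proof.* **Stage A: a tree.** For $\gamma<\kappa$ let $\Gamma_\gamma$ be the free group whose generators are the finite subsets of $\omega\cup\gamma$. Let $\Gamma$ be the finite support product of these groups, with subgroups $\Gamma_{<\delta}$ and $\Gamma_{\ge\delta}$. It acts on each $\prod_{\gamma<\delta}\Gamma_\gamma$ by left multiplication.

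We first add a coherent $\kappa$-Souslin tree in the standard way. The conditions are the members of these products, for $\delta<\kappa$. A condition $q$ extends $p$ if it is at least as long and $q\restriction\mathrm{dom}(p)$ differs from $p$ finitely often. Every extension of $p$ is equivalent to an end extension of $p$, and a chain of fewer than $\kappa$ end extensions has a union. So no sequences of length $<\kappa$ are added. The forcing has size $\kappa$, so it preserves cofinalities and our hypotheses.

The generic filter, ordered by inclusion, is a tree. Its level $S_\delta$ is a single $\Gamma$-orbit, of size at most $|\delta|+\aleph_0$.

$(*)_1$ This tree has no antichain of size $\kappa$.

[Why? Let $p$ force that $\dot A$ is a maximal antichain. For each $g\in\Gamma_{<\mathrm{dom}(p)}$ there is an end extension $q$ of $p$ which forces that $gq$ extends a member of $\dot A$. Do this successively for all such $g$, and repeat the process $\omega$ times with the lengthened conditions. The union forces that every node on its level extends a member of $\dot A$. So it forces $|\dot A|<\kappa$.]

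From now on $V$ denotes this extension.

**Stage B: equivariant operators.** The restriction maps $S_{\delta'}\to S_\delta$ give inclusions $M(S_\delta,J)\subseteq M(S_{\delta'},J)$. Let $M^*(J)=\bigcup_{\delta<\kappa}M(S_\delta,J)$. The group acts on it by $(gf)(s)=f(g^{-1}s)$, and $M(S_\delta,J)$ is exactly the set of points fixed by $\Gamma_{\ge\delta}$.

We consider Markov operators on $M^*(J)$ which commute with $\Gamma$. They preserve each $M(S_\delta,J)$, so they form a compact semigroup. Fact 1.3 and Lemma 2.4 hold for them, with the same proofs.

An equivariant retraction gives an algebra $\mathbb B^\delta$ on each level. These form a chain of complete subalgebras. Let $\mathbb B$ be the union.

$(*)_2$ $\mathbb B$ is $\kappa$-c.c., and hence complete.

[Why? Take $\kappa$ nonzero elements $b_\alpha\in\mathbb B^{\delta_\alpha}$. By 1.4(4) there are $s_\alpha\in S_{\delta_\alpha}$ and sets $Z_\alpha$ of positive measure on which $b_\alpha(s_\alpha)>1/2$. We may assume that all $m(Z_\alpha)>1/n$ for a fixed $n$. By $(*)_1$ and the Erdős–Dushnik–Miller theorem $\kappa\to(\kappa,\omega)^2$, the nodes $s_\alpha$ are pairwise comparable for infinitely many $\alpha$. Two of the corresponding sets $Z_\alpha,Z_\beta$ meet in positive measure. Then $b_\alpha+b_\beta\not\le1$, so $b_\alpha$ and $b_\beta$ are compatible.]

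The group $\Gamma$ acts on $\mathbb B$ by automorphisms. The *height* of a name for a real is the least $\delta$ for which it is a $\mathbb B^\delta$-name. We use parts $D=(\delta,A)$ with $|A|<\kappa$, where $M_D=M(S_\delta,A\cap J)$. Each $M_D$ is $\Gamma$-invariant and has size $<\kappa$.

**Stage C: the collapse.** Let $J_0=\lambda$, with Lebesgue measure on each coordinate. For $\gamma<\kappa$ fix an ultrafilter $\mathcal U_\gamma$ on the generators of $\Gamma_\gamma$ which contains $\{w:\zeta\in w\}$ for each $\zeta\in\omega\cup\gamma$. Put
$$(T_\gamma f)(s)=\lim_{w\to\mathcal U_\gamma}f(sw).$$
Here $s$ lies on a sufficiently high level, and $sw$ is $s$ with $s(\gamma)$ multiplied on the right by $w$.

Each $T_\gamma$ is equivariant and respects all pairs $((\delta,A),\{\alpha\})$ with $\alpha\in\lambda\setminus A$. It fixes the indicators $d_{\gamma',k,w}$ of the statements "the $k$-th letter of the reduced word $s(\gamma')$ is the generator $w$". For $\zeta<\gamma$ it sends
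$$d_{\gamma,\zeta}=\sup\{d_{\gamma,k,w}:k<\omega,\ \zeta\in w\}$$
to $1$, and it fixes $d_{\gamma',\zeta}$ when $\gamma'\neq\gamma$.

Use finite compositions, compactness and 1.3. We get an equivariant retraction $\rho_0$ which respects those pairs, fixes all $d_{\gamma,k,w}$, and sends all $d_{\gamma,\zeta}$ to $1$.

For fixed $\gamma$ and $k$, at most one $d_{\gamma,k,w}$ lies in $G$. By 1.4(1), the finite sets $w$ selected in this way cover $\gamma$. So every $\gamma<\kappa$ becomes countable. The names $r_\alpha$ are $\Gamma$-invariant. Let $R=\{r_\alpha:\alpha<\lambda\}$.

**Stage D: the induction.** At step $\xi<\theta$ we add a coordinate $e_\xi$ and a set $\Lambda_\xi$ of $\lambda$ labels. Let $J_\xi$ be the set of coordinates present before this step. At step $\xi$ we also define sets $h(a,\delta,u)\subseteq J_\xi$ of size $<\kappa$, for $a\in\Lambda_\xi$, $\delta<\kappa$ and $u\subseteq J_\xi$ with $|u|\le|\delta|+\aleph_0$.

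Call $(\delta,A)$ *$\xi$-closed* if $|A|<\kappa$ and, whenever $\zeta<\xi$ and $a\in A\cap\Lambda_\zeta$, we have $e_\zeta\in A$ and $h(a,\delta,u)\subseteq A$ for all $u\subseteq A$ for which it is defined. Since $\kappa$ is inaccessible, every $(\delta,A)$ with $|A|<\kappa$ enlarges to a $\xi$-closed $(\delta,A')$.

We choose equivariant retractions $\rho_\xi$ on $M^*(J_\xi)$, each extending the earlier ones. The demand is that $\rho_\xi$ respects $((\delta,A),\{\alpha\})$ whenever $(\delta,A)$ is $\xi$-closed and $\alpha\in\lambda\setminus A$. Limits are handled by 2.4. Stages E–G carry out step $\xi$. In them, names and models refer to the algebra $\mathbb B_\xi$ of $\rho_\xi$.

**Stage E: thin sets.** If $D$ is $\xi$-closed, then $W_D\cap2^\omega$ is countable in $W$ and has a $\Gamma$-invariant name. In $W$, call $X\subseteq2^\omega$ *thin* if $X\cap\psi[R]$ is countable for every Borel $\psi:2^\omega\to2^\omega$.

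A *candidate* consists of $\xi$-closed parts $\langle D_\gamma:\gamma<\kappa\rangle$ and a $\Gamma$-invariant name $\dot X$ for a thin subset of $\bigcup_\gamma W_{D_\gamma}$. Up to forced equality there are at most $\lambda^\kappa=\lambda$ candidates.

$(*)_3$ Every thin set of size at most $\kappa$ in $W$ is contained in the value of a candidate.

[Why? Take a name $\dot X_0$ for it which is forced to be thin and of size at most $\kappa$. Choose the $D_\gamma$ so that $\dot X_0\subseteq\bigcup_\gamma W_{D_\gamma}$ is forced. Let $\dot X$ name $\bigcup_{g\in\Gamma}g\dot X_0$. We check that it is thin.

For a $\xi$-closed $D$, the set $Q_D=\bigcup\{\psi[R]:\psi\text{ is coded in }W_D\}$ has an invariant name. The set $\dot X_0\cap Q_D$ is forced to be countable. So for some $\xi$-closed $D'$ it is forced to be contained in $W_{D'}$. Applying each $g\in\Gamma$, we see that $\dot X\cap Q_D\subseteq W_{D'}$ is forced. Every $\psi$ is coded in some $W_D$.]

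**Stage F: the tasks.** Assign to each $a\in\Lambda_\xi$ a candidate $(\langle D^a_\gamma\rangle,\dot X_a)$, using all candidates. For $x\in X_a$ let $j_a(x)$ be the least $\gamma$ with $x\in W_{D^a_\gamma}$. The function $j_a:X_a\to\kappa$ is countable-to-one and has an invariant name.

Well-order the names of reals as $\langle x_i\rangle$, with nondecreasing heights. Put
$$b_{a,i,\gamma}=[\![\,x_i\in\dot X_a,\ j_a(x_i)=\gamma,\text{ and }x_{i'}\ne x_i\text{ for all }i'<i\,]\!].$$
If $x_i$ has height $\le\delta$, then $\Gamma_{\ge\delta}$ fixes every name in this statement. Hence $b_{a,i,\gamma}\in\mathbb B^\delta_\xi$.

The *task of level $\delta$* consists of all quadruples
$$(a,\ gb_{a,i,\gamma},\ gx_i,\ r_\gamma)$$
with $a\in\Lambda_\xi$, $g\in\Gamma$, $\gamma<\kappa$ and $x_i$ of height $\le\delta$. It satisfies 3.2(1), since $gb_{a,i,\gamma}$ forces $j_a(gx_i)=\gamma$.

To define $h(a,\delta,u)$, consider the $(i,\gamma)$ such that
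$$b_{a,i,\gamma}\wedge[\![x_i\in\psi[R]]\!]\neq0$$
for some name $\psi$ of a Borel function whose code is supported by $(\delta,u)$. There are fewer than $\kappa$ such names. For each of them, thinness and the $\kappa$-c.c. leave fewer than $\kappa$ such $(i,\gamma)$. Put into $h(a,\delta,u)$ all these $\gamma$, and the coordinates of supports of size $<\kappa$ for these $x_i$ and $b_{a,i,\gamma}$.

Each of these $x_i$ has height $\le\delta$. Indeed, a nonzero condition below $b_{a,i,\gamma}$ forces $x_i=\psi(r_\alpha)$ for some $\alpha$. The real $\psi(r_\alpha)$ has a name $x_{i'}$ of height $\le\delta$, and $i\le i'$ by the definition of $b_{a,i,\gamma}$.

Now let $D=(\delta,A)$ be $(\xi+1)$-closed, $\alpha\in\lambda\setminus A$ and $a\in A\cap\Lambda_\xi$. By 2.3, every real of $W_{D\cup\{\alpha\}}$ is $\psi(r_\alpha)$ for some $\psi$ coded in $W_D$. A name for that code is supported by some $(\delta,u)$ with $u\subseteq A$ and $|u|\le|\delta|+\aleph_0$. So for each $(i,\gamma)$, one of the following holds:

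- $b_{a,i,\gamma}\Vdash x_i\notin W_{D\cup\{\alpha\}}$;
- $b_{a,i,\gamma}$, $x_i$ and $r_\gamma$ are supported by $D$.

Both alternatives are preserved by $\Gamma$. Thus 3.4(c) holds for this pair and the task of any level $\delta'\ge\delta$.

**Stage G: an equivariant solution.** Fix $\delta'<\kappa$. By 3.4 there is a solution $T$ of the task of level $\delta'$ which respects all the pairs just considered with $\delta\le\delta'$. The group $\Gamma_{<\delta'}$ acts simply transitively on $S_{\delta'}$. Fix $s_0\in S_{\delta'}$ and put
$$(\bar Tf)(gs_0)=\big(T(g^{-1}f)\big)(s_0)\qquad(g\in\Gamma_{<\delta'}).$$
Then $\bar T$ is an equivariant Markov operator on $M(S_{\delta'},J_{\xi+1})$.

If $T(gf)=gf'$ for all $g$, then $\bar Tf=f'$. The retraction $\rho_\xi$ is equivariant, the family of tests is $\Gamma$-invariant, and $\Gamma$ fixes each $N_k$. So $\bar T$ is a solution.

It also respects the same pairs. The formula preserves the restriction to coordinates in $A$ or $A\cup\{\alpha\}$, and it preserves commutation with $\int_U$. Equivariance preserves the level $\delta$.

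The restriction of $\bar T$ to a lower level solves the task of that level. Take a limit as $\delta'\to\kappa$ and apply 1.3. We get an equivariant retraction $\rho_{\xi+1}$ which solves the tasks of all levels and respects the required pairs.

Apply 3.3 on each level. The step adds a function dominating $W\cap\omega^\omega$, an infinite set $l_\xi$, and a function $\mathbf c_\xi$ such that:

$(*)_4$ If $a\in\Lambda_\xi$ and $x\in X_a$, then $\mathbf c_\xi(a,x\restriction n)=r_{j_a(x)}(n)$ for all but finitely many $n\in l_\xi$.

**Stage H: the final model.** Since $\theta>\kappa$ is regular, $\bigcup_{\xi<\theta}\mathbb B_\xi$ is $\kappa$-c.c. and complete. It has size $\lambda$. Every $\kappa$-sequence of reals in the extension lies in some $W_\xi=V[G\cap\mathbb B_\xi]$. By Stage C, $\kappa=\aleph_1$, and the rest of (α) follows as in 4.1.

Each Borel null set has a code named in some $\mathbb B_\xi$ and supported by a $\xi$-closed $(\delta,A)$. By 2.3 it omits $r_\alpha$ for every $\alpha\notin A$, and $A$ is now countable. So $R$ is a Sierpiński set, which proves (β).

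For (γ), suppose that $X\subseteq2^\omega$ has size $\aleph_1$ and strong measure zero. Choose $\xi$ with $X\in W_\xi$.

*Case 1: $X$ is not thin in $W_\xi$.* Then $X\cap\psi[R]$ is uncountable for some Borel $\psi$. Let $\nu$ be the image of Lebesgue measure under $\psi$, and let $X'$ be $X$ without the countably many atoms of $\nu$. A strong measure zero set is null for every finite atomless Borel measure. So $X'$ is $\nu$-null, and $\psi^{-1}[X']$ is Lebesgue null. But it contains uncountably many members of $R$, a contradiction.

*Case 2: $X$ is thin in $W_\xi$.* By $(*)_3$, $X\subseteq X_a$ for some $a\in\Lambda_\xi$. The map
$$\Phi(x)=\langle\mathbf c_\xi(a,x\restriction n):n\in l_\xi\rangle$$
from $2^\omega$ to $2^{l_\xi}$ is uniformly continuous. So $\Phi[X]$ has strong measure zero and is null. Hence the set of $y\in2^\omega$ such that $y\restriction l_\xi$ differs finitely from a member of $\Phi[X]$ is null. By $(*)_4$ it contains $r_{j_a(x)}$ for all $x\in X$. As $j_a$ is countable-to-one, these are uncountably many members of $R$, a contradiction. $\square_{5.1}$

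**5.2 Discussion.** We do not know whether the inaccessible can be removed from 5.1. No large cardinal is used in 4.1.

## Glossary

- 1.1: coordinate, $M(S,J)$, part, support.
- 1.2: Markov operator, retraction.
- 1.4–1.6: $H$, $\mathbb B$, $W_D$, $\mathrm{Lim}$, $H[Y]$, $\hat f$.
- 2.1: pair, respecting a pair.
- 3.1, 3.2: label, place, task, test, solution.
- 4.1: colour, depth, $\xi$-pair, rank.
- 5.1: height, thin set, candidate.
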